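\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsfonts,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\mbf}{\mathbf}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Property (T) and the Complexity of Borel Paradoxical Decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a countable group has Kazhdan's property (T) if and only if, in each of its Borel actions, every invariant \emph{finitely additive} Borel probability measure is a limit of invariant countably additive ones.
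As an application, every free Borel action of $\SL_n(\Z)$, $n\ge 3$, either preserves a probability measure or has a paradoxical decomposition with finitely many Borel pieces.
The existence of such a decomposition is therefore a $\mbf\Pi^1_1$ property of these actions.
For free actions of $\F_2$, we show that it is $\mbf\Sigma^1_2$-complete.
\end{abstract}

\maketitle

\section{Introduction}

A basic task of descriptive set theory is to decide which Borel problems are governed by a \emph{dichotomy theorem}, that is, by a single simple obstruction.
Smoothness and countable Borel colorability are problems of this kind \cite{HKL,KST}.
Finite Borel colorability is not, since it is $\mbf\Sigma^1_2$-complete by a theorem of Todor\v{c}evi\'c and Vidny\'anszky \cite{TV}.
Greb\'ik and Higgins \cite{GH} proved the same for finite Borel asymptotic dimension, motivated by the open problem of the complexity of hyperfiniteness.
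Both completeness results exploit the same phenomenon: a Borel function $X\to\N$ may grow along orbits faster than any bound fixed in advance.
In this paper we show that \emph{Kazhdan's property (T)} removes this difficulty from one of the oldest problems of the subject, the existence of paradoxical decompositions, and that a dichotomy theorem results.

Let $\Gamma$ be a countable group and let $X$ be a \emph{Borel $\Gamma$-space}, i.e., a standard Borel space with a Borel action of $\Gamma$.
A \emph{mean} on $X$ is a finitely additive probability measure on the Borel sets, and a \emph{measure} is a countably additive one.
For Borel sets $A,B\subseteq X$, we write $A\sim B$ if $A$ can be cut into finitely many Borel pieces whose translates partition $B$, and $A\preceq B$ if this holds for a subset of $B$.
We write $kA$ for $k$ disjoint copies of $A$.
The space $X$ is \emph{Borel paradoxical} if it has a Borel partition $X=A\sqcup B$ with $A\sim X\sim B$.
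A set is \emph{syndetic} if finitely many of its translates cover $X$.

Tarski proved that an action is paradoxical with \emph{arbitrary} pieces if and only if there is no invariant finitely additive probability measure on all subsets (see \cite{TW}).
Nadkarni \cite{Nad} and Becker and Kechris \cite{BK} proved that $X$ is paradoxical with \emph{countably many} Borel pieces if and only if it has no invariant measure.
With finitely many Borel pieces the situation is much less clear; see \cite[Section~3.5]{FKSV}.
Invariant means are an obstruction, and they can be very far from measures.
For example, Conley, Jackson, Marks, Seward and Tucker-Drob \cite{CJMST} used Borel determinacy to find an invariant mean for a free \emph{hyperfinite} action of a nonamenable group.

Our main result identifies the groups for which invariant measures account for all invariant means.

\begin{thm}\label{thm:main}
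Let $\Gamma$ be a countable group. The following are equivalent, where in \textup{(ii)--(vi)} the space $X$ ranges over all nonempty Borel $\Gamma$-spaces.
\begin{enumerate}
\item[(i)] $\Gamma$ has property \textup{(T)}.
\item[(ii)] Every invariant mean on $X$ is a setwise limit of a net of invariant measures.
\item[(iii)] If $f:X\to\R$ is bounded and Borel and $\int f\,d\mu=0$ for every invariant measure $\mu$, then $f$ is a finite sum of functions $\varphi-\varphi\circ\gamma$ with $\varphi$ bounded and Borel and $\gamma\in\Gamma$.
\item[(iv)] If $A,B\subseteq X$ are syndetic Borel sets and $\mu(A)=\mu(B)$ for every invariant measure $\mu$, then $kA\sim kB$ for some $k\ge1$.
\item[(v)] If $X$ has no invariant measure, then $(k+1)X\preceq kX$ for some $k\ge 1$.
\item[(vi)] If $X$ has an invariant mean, then it has an invariant measure.
\end{enumerate}
\end{thm}

To our knowledge, no infinite group was known to satisfy (vi).
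The main tool in the proof is the following statement, which says that, as far as invariant means can tell, every Borel function is bounded on each orbit.

\begin{thm}\label{thm:majorant}
Let $\Gamma$ have property \textup{(T)}, let $X$ be a Borel $\Gamma$-space, and let $N:X\to\N$ be Borel.
For every $\eps>0$ there is a $\Gamma$-invariant Borel function $\sigma:X\to\N$ such that $m(\{N>\sigma\})\le\eps$ for every invariant mean $m$.
\end{thm}

\begin{remark}[Connections to the Ruziewicz problem]\label{rem:Ruz}
It is classical that $\Gamma$ has property (T) if and only if the integral is the only invariant mean on $L^\infty(\mu)$ for each ergodic invariant measure $\mu$ \cite{CW,Ros,Sch}.
Theorem~\ref{thm:main} is about means that need not vanish on null sets.
The closest earlier work on these is Slutsky's recent solution of the Borel Ruziewicz problem \cite{Slu}.
He gives a criterion, for homeomorphisms of a $\sigma$-compact space, for all invariant means to vanish on the null sets of one given quasi-invariant measure.
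For a Kazhdan group, his criterion yields (ii) for uniquely ergodic continuous actions on compact metrizable spaces.
Theorem~\ref{thm:main} assumes no topology and no reference measure.

Condition (ii) describes the invariant means completely.
If $x\mapsto\mu_x$ is the ergodic decomposition of $X$, then $f(x)-\int f\,d\mu_x$ has integral zero for all invariant measures.
Hence every invariant mean satisfies $m(f)=m(x\mapsto\int f\,d\mu_x)$, and so is a finitely additive mixture of ergodic measures.
\end{remark}

Cancellation of multiples is a matching problem, and matching theorems often fail in the Borel setting \cite{Mar}.
For free actions of $\SL_n(\Z)$, we can nevertheless remove the multiple from (v).

\begin{thm}\label{thm:SL}
Let $n\ge3$, and let $X$ be a free Borel $\SL_n(\Z)$-space. Exactly one of the following holds.
\begin{enumerate}
\item[(i)] $X$ has an invariant measure.
\item[(ii)] $X$ is Borel paradoxical.
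\end{enumerate}
\end{thm}

In particular, all free hyperfinite actions of $\SL_n(\Z)$ are Borel paradoxical, in contrast with \cite{CJMST}.
Our last result shows that no obstruction of comparable simplicity exists for the free group $\F_2$.

\begin{thm}\label{thm:complexity}\leavevmode
\begin{enumerate}
\item[(i)] If $\Gamma$ has property \textup{(T)}, then the set \textup(of codes\textup) of Borel $\Gamma$-spaces with no invariant mean is $\mbf\Pi^1_1$.
For $n\ge3$, the set of Borel paradoxical free $\SL_n(\Z)$-spaces is $\mbf\Pi^1_1$.
\item[(ii)] The set of free Borel $\F_2$-spaces with no invariant mean and the set of Borel paradoxical free $\F_2$-spaces are both $\mbf\Sigma^1_2$-complete.
\end{enumerate}
\end{thm}

We do not determine the complexity of hyperfiniteness. All the actions constructed in the proof of (ii) are hyperfinite.

Section~\ref{sec:prelim} fixes notation and records two consequences of the Hahn--Banach theorem.
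Theorem~\ref{thm:majorant} is proved in Section~\ref{sec:majorant} and Theorem~\ref{thm:main} in Section~\ref{sec:main}.
Sections~\ref{sec:SL} and~\ref{sec:complexity} contain the proofs of Theorems~\ref{thm:SL} and~\ref{thm:complexity}, and Section~\ref{sec:open} lists some questions.

\section{Preliminaries}\label{sec:prelim}

Let $B(X)$ be the space of bounded real Borel functions on $X$ with the supremum norm.
We identify means with positive linear functionals $m$ on $B(X)$ such that $m(1)=1$.

For bounded Borel $u,v:X\to\N$, we write $u\preceq v$ if there are a finite $Q\subseteq\Gamma$ and a Borel injection from $\{(x,i):i<u(x)\}$ to $\{(x,i):i<v(x)\}$ that sends each $(x,i)$ into $Qx\times\N$.
We write $u\sim v$ if it can be chosen bijective, and we identify $kA$ with $k\one_A$.
These relations are transitive and compatible with addition.
By the Schr\"oder--Bernstein argument, $u\preceq v\preceq u$ implies $u\sim v$.
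In particular, $X$ is Borel paradoxical if and only if $2X\preceq X$.

Every Borel $\Gamma$-space is isomorphic to an invariant Borel subset of the compact shift space $(2^\N)^\Gamma$.
A \emph{code} for a Borel $\Gamma$-space is a Borel code for such a subset.
The codes form a $\mbf\Pi^1_1$ set, as do the codes of free spaces.
Completeness is meant with respect to Borel reductions.
Our reference for descriptive set theory is \cite{Kec}.

\medskip
\noindent{\bf Flows.}
Suppose that $\Gamma$ is generated by a finite symmetric set $S\ni1$, and put $d=|S|$.
Let $\rho$ be the distance in the Schreier graph on $X$.
A \emph{flow} is a tuple $\varphi=(\varphi_s)_{s\in S}\in B(X)^S$. We set
\[
\|\varphi\|=\max_{s\in S}\|\varphi_s\|,\qquad \dv\varphi=\sum_{s\in S}(\varphi_s-\varphi_s\circ s).
\]
A mean is invariant if and only if it vanishes on all divergences.

\begin{lem}\label{lem:tarski}
If $X$ has no invariant mean, then there is an $\N$-valued flow $\varphi$ with $\dv\varphi\ge1$.
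\end{lem}

\begin{proof}
If the subspace of divergences missed the open cone $\{g:\inf g>0\}$, a separating functional would be a multiple of an invariant mean.
So $\dv\psi\ge1$ for some flow $\psi$, and by adding constants we may assume $\psi\ge0$.
Take $\varphi_s=\lfloor(d+1)\psi_s\rfloor$.
\end{proof}

\noindent{\bf Property (T).}
Suppose now that $\Gamma$ has property (T); see \cite{BHV}.
Then $\Gamma$ is finitely generated, and we fix $S$ as above.
In a unitary representation, let $P$ be the average of the operators $s\in S$, and let $\bar\xi$ be the projection of $\xi$ to the invariant vectors.
There is $\lambda<1$, independent of the representation, such that $P$ has norm at most $\lambda$ on the orthogonal complement of the invariant vectors.
With $\kappa=(1-\lambda)^{-1}$, this gives
\begin{equation}\label{eq:T}
\|P^R\xi-\bar\xi\|\le\lambda^R\|\xi\|,\qquad \|\xi-\bar\xi\|\le\kappa\max_{s\in S}\|s\xi-\xi\|.
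\end{equation}
The point of the next lemma is that the bound on the flow depends on neither $X$ nor $f$.

\begin{lem}\label{lem:cert}
Let $\Gamma$ have property \textup{(T)}, let $f\in B(X)$ with $\|f\|\le1$, let $\eps>0$, and put $L=8\kappa^2/\eps$.
\begin{enumerate}
\item[(a)] If $m(f)\le0$ for all invariant means $m$, then $f\le\dv\varphi+\eps$ for a flow with $\|\varphi\|\le L$.
\item[(b)] If $m(f)=0$ for all invariant means $m$, then $\|f-\dv\varphi\|\le\eps$ for a flow with $\|\varphi\|\le L$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $B(X)=C(\Omega)$ for a compact $\Gamma$-space $\Omega$, so that functionals are signed Radon measures on $\Omega$.
For such a $\nu$, put $\partial\nu=\sum_{s}\|s\nu-\nu\|$.
Then $\sup_{\|\varphi\|\le L}\nu(\dv\varphi)=L\,\partial\nu$.

Suppose that $\nu\ge0$ and $\|\nu\|\le1$.
Let $\omega=\sum_\gamma c_\gamma\,\gamma\nu$ with summable $c_\gamma>0$, and consider $\xi=(d\nu/d\omega)^{1/2}$ in the Koopman representation on $L^2(\omega)$.
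We have $\|s\xi-\xi\|^2\le\|s\nu-\nu\|$.
The functional $\bar\nu=\bar\xi^{\,2}\omega$ is positive and invariant, and by \eqref{eq:T},
\begin{equation}\label{eq:near}
\|\nu-\bar\nu\|\le\|\xi-\bar\xi\|\,\|\xi+\bar\xi\|\le2\kappa\sqrt{\partial\nu}.
\end{equation}

Assume that the conclusion fails.
Separate the convex set $\{f-\dv\varphi:\|\varphi\|\le L\}$ from the open convex set $\{g:\sup g<\eps\}$ in case (a), and from $\{g:\|g\|<\eps\}$ in case (b).
We obtain $\nu$ of norm one, positive in case (a), with
\[
\nu(f)\ge L\,\partial\nu+\eps.
\]
Apply \eqref{eq:near} to $\nu^+$ and $\nu^-$, noting that $\partial\nu^\pm\le\partial\nu$.
The hypothesis on $f$ gives
\[
\nu(f)\le4\kappa\sqrt{\partial\nu}\le L\,\partial\nu+4\kappa^2/L=L\,\partial\nu+\eps/2,
\]
a contradiction.
\end{proof}

\section{Invariant majorants}\label{sec:majorant}

In this section we prove Theorem~\ref{thm:majorant}.
The plan is as follows.
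A slowly varying partition of unity lets us combine infinitely many of the flows from Lemma~\ref{lem:cert}.
This gives a Borel--Cantelli lemma for invariant means, valid for sets whose sizes decay at a fixed exponential rate.
Property (T) is then used a second time, to construct conditional expectations that work for all invariant means at once.
They allow us to choose invariant thresholds between which the level sets of $N$ decay at the required rate.

The first lemma holds for every finitely generated group.
Its proof uses geometric decay and correlated sampling in the manner of randomized graph partitions and rounding schemes, cf.\ \cite{LS,KT}.

\begin{lem}\label{lem:unity}
Let $\eta>0$ and $k\in\N$ satisfy $\sum_{n\ge k}e^{-\eta n}\le\eta$, and let $(B_n)_{n\ge k}$ be Borel sets.
There are Borel functions $w_n\ge0$, $n\ge k$, such that
\begin{enumerate}
\item[(a)] $\sum_nw_n\le1$, with equality on $\bigcup_nB_n$;
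\item[(b)] $w_n(x)=0$ unless $\rho(x,B_n)\le n$;
\item[(c)] $\sum_n|w_n(x)-w_n(sx)|\le4\eta$ for all $x\in X$ and $s\in S$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $a_n(x)=e^{-\eta\rho(x,B_n)}$ if $\rho(x,B_n)\le n$, and $a_n(x)=0$ otherwise. Put
\[
w_n=a_n\prod_{k\le j<n}(1-a_j).
\]
Let $(U_n)_{n\ge k}$ be independent and uniform in $[0,1)$, and let $\iota(x)$ be the least $n$ with $U_n<a_n(x)$, or $\infty$ if there is none.
Then $w_n(x)=\Pr(\iota(x)=n)$, which gives (a) and (b).

Let $y=sx$. Since $\rho(x,B_n)$ and $\rho(y,B_n)$ differ by at most one,
\[
|a_n(x)-a_n(y)|\le\eta\max(a_n(x),a_n(y))+e^{-\eta n}.
\]
For $\iota=\min(\iota(x),\iota(y))$ we have $\Pr(\iota=n)=\Pr(\iota\ge n)\max(a_n(x),a_n(y))$. Therefore
\[
\Pr(\iota(x)\ne\iota(y))=\sum_n\Pr(\iota\ge n)\,|a_n(x)-a_n(y)|\le\eta\sum_n\Pr(\iota=n)+\sum_ne^{-\eta n}\le2\eta,
\]
and (c) follows.
\end{proof}

For the rest of the section, $\Gamma$ has property (T).
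We assume that $X$ has an invariant mean, as otherwise Theorem~\ref{thm:majorant} is vacuous.
Define
\[
p(f)=\max\{m(f):m\text{ is an invariant mean}\},\qquad p(A)=p(\one_A),\qquad \delta_n=(2d)^{-n}.
\]

\begin{lem}\label{lem:BC}
If $B_n$ are Borel sets with $p(B_n)\le\delta_n$ for all $n$, then $p(\bigcup_{n\ge k}B_n)\to0$ as $k\to\infty$.
\end{lem}

\begin{proof}
For $n\ge2$ we have $p(S^nB_n)\le2^{-n}\le1/4$.
Lemma~\ref{lem:cert}(a), applied to $\one_{S^nB_n}-1/4$ with $\eps=1/4$, gives a flow $\varphi^n$ with $\|\varphi^n\|\le L=32\kappa^2$ and $\dv\varphi^n\ge1/2$ on $S^nB_n$.

Given $\eta>0$, take $k\ge2$ large enough for Lemma~\ref{lem:unity}, and put $\varphi=\sum_{n\ge k}w_n\varphi^n$. Then
\[
\dv\varphi(x)=\sum_nw_n(x)\dv\varphi^n(x)+\sum_{s}\sum_n\bigl(w_n(x)-w_n(sx)\bigr)\varphi^n_s(sx).
\]
The first sum is nonnegative, and it is at least $1/2$ on $B=\bigcup_{n\ge k}B_n$.
The second has absolute value at most $4dL\eta$.
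Applying any invariant mean, we get $p(B)\le8dL\eta$.
\end{proof}

Call a Borel set $Z$ \emph{negligible} if $p(Z)=0$.
In Lemma~\ref{lem:BC}, the set $\limsup_nB_n$ is negligible.
Countable unions of negligible sets are negligible too, as we see by listing each set infinitely often.

\begin{lem}\label{lem:glue}
Let $(X_i)$ be a countable partition of $X$ into invariant Borel sets, and let $f\in B(X)$.
If $p(f\one_{X_i})\le0$ for every $i$, then $p(f)\le0$.
\end{lem}

\begin{proof}
Assume $\|f\|\le1$, and let $\eps>0$.
Lemma~\ref{lem:cert}(a) gives uniformly bounded flows $\varphi^i$ with $f\one_{X_i}\le\dv\varphi^i+\eps$.
The flow $\varphi$ that equals $\varphi^i$ on $X_i$ satisfies $f\le\dv\varphi+\eps$, so $p(f)\le\eps$.
\end{proof}

\begin{lem}\label{lem:cond}
For every Borel set $A$ there is an invariant Borel function $g:X\to[0,1]$ such that $m(A\cap C)=m(g\one_C)$ for all invariant means $m$ and all invariant Borel sets $C$.
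\end{lem}

\begin{proof}
Let $Pf=\frac1d\sum_sf\circ s$ and $f_n=P^{R_n}\one_A$, where $(R_n)$ is increasing and $4^{n+1}d\lambda^{2R_n}\le\delta_n$.
An invariant mean $m$ defines an invariant inner product $m(ff')$ on $B(X)$, so \eqref{eq:T} gives
$m\bigl((f_n-f_{n+1}\circ s)^2\bigr)\le4\lambda^{2R_n}$ for $s\in S$.
By Chebyshev's inequality, the set
\[
B_n=\{x:|f_n(x)-f_{n+1}(sx)|>2^{-n}\text{ for some }s\in S\}
\]
satisfies $p(B_n)\le\delta_n$.
Thus $Z=\Gamma\cdot\limsup_nB_n$ is negligible.
Since $1\in S$, the functions $f_n$ converge off $Z$, and the limit $g$ is invariant. Put $g=0$ on $Z$.

Outside $Z\cup\bigcup_{n\ge k}B_n$ we have $|g-f_k|\le2^{1-k}$, so $p(|g-f_k|)\to0$ by Lemma~\ref{lem:BC}.
It remains to note that $m(f_k\one_C)=m(A\cap C)$ for every $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:majorant}]
Let $g_i$ be given by Lemma~\ref{lem:cond} for the set $\{N=i\}$.
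The invariant set $C=\{\sum_{i\le n}g_i>2\}$ satisfies $2m(C)\le m(\{N\le n\}\cap C)\le m(C)$ for every invariant mean $m$, so it is negligible.
Hence $\{\sum_ig_i>2\}$ is negligible.
After resetting all $g_i$ to zero on this set, we have $\sum_ig_i\le2$ everywhere.

Let $\sigma_j(x)$ be the least $n\ge j$ such that $\sum_{i>n}g_i(x)\le\delta_j$.
The functions $\sigma_j$ are invariant and Borel, and they increase to infinity.
Put $B_j=\{\sigma_j<N\le\sigma_{j+1}\}$.
For $C=\{\sigma_j=a,\ \sigma_{j+1}=b\}$ and any invariant mean $m$,
\[
m(B_j\cap C)=m\Bigl(\one_C\sum_{a<i\le b}g_i\Bigr)\le\delta_j\,m(C).
\]
Lemma~\ref{lem:glue}, applied to $\one_{B_j}-\delta_j$, gives $p(B_j)\le\delta_j$.
Since $\{N>\sigma_k\}=\bigcup_{j\ge k}B_j$, Lemma~\ref{lem:BC} shows that $\sigma=\sigma_k$ works for large $k$.
\end{proof}

\section{The characterization of property (T)}\label{sec:main}

We now prove Theorem~\ref{thm:main}.
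In the first two subsections, $\Gamma$ has property (T), and we derive (ii)--(vi).
In the third, we give one example that refutes all of them for a group without property (T).

\subsection{From majorants to measures}

\begin{prop}\label{pr:below}
Suppose that $X$ has an invariant mean. If $f_n,f\in B(X)$ and $f_n$ increases pointwise to $f$, then $p(f_n)\to p(f)$.
\end{prop}

\begin{proof}
Let $a=\lim_np(f_n)$ and $\eps>0$.
Let $N(x)$ be the least $n$ with $f_n(x)>f(x)-\eps$, take $\sigma$ from Theorem~\ref{thm:majorant}, and put $h(x)=f_{\sigma(x)}(x)$.
The restriction of an invariant mean to an invariant set is a multiple of an invariant mean.
Therefore $p((h-a)\one_{\{\sigma=n\}})\le0$ for all $n$, and $p(h)\le a$ by Lemma~\ref{lem:glue}.
Since $f\le h+\eps+\|f-f_0\|\one_{\{N>\sigma\}}$, we get $p(f)\le a+\eps+\eps\|f-f_0\|$.
\end{proof}

We use Choquet's capacitability theorem \cite[Theorem~30.13]{Kec} in the following form.
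Let $c$ be a monotone $[0,1]$-valued function on the Borel subsets of a compact metrizable space.
Suppose that $c$ is continuous along increasing sequences, and that $c(K)=\inf\{c(U):U\supseteq K\text{ open}\}$ for compact $K$.
Then $c(A)=\sup\{c(K):K\subseteq A\text{ compact}\}$ for all Borel $A$.
(To obtain a capacity on all subsets, take the infimum over Borel supersets.)

\begin{prop}\label{pr:sup}
If $X$ has an invariant mean, then it has an invariant measure, and $p(f)=\sup_\mu\int f\,d\mu$ for every $f\in B(X)$, where $\mu$ ranges over invariant measures.
\end{prop}

\begin{proof}
First let $X=Y=(2^\N)^\Gamma$.
For Borel $A\subseteq Y\times[0,1]$, let $u_A(y)$ be the Lebesgue measure of the section $A_y$, and put $c(A)=p(u_A)$.
By Proposition~\ref{pr:below}, $c$ is continuous along increasing sequences.

Let $K$ be compact, and let $K_j$ be its closed $1/j$-neighborhood.
The functions $u_{K_j}$ are upper semicontinuous and decrease to $u_K$.
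Choose invariant means $m_j$ with $m_j(u_{K_j})=c(K_j)$, and let $\mu_j$ be the invariant measure that agrees with $m_j$ on $C(Y)$.
A bounded upper semicontinuous function $v$ is a decreasing limit of continuous functions, so $\int v\,d\mu_j\ge m_j(v)$.
In particular, $\int u_{K_i}\,d\mu_j\ge c(K_j)$ for $i\le j$.
If $\mu$ is a weak limit point of $(\mu_j)$, then upper semicontinuity gives $\int u_{K_i}\,d\mu\ge\lim_jc(K_j)$ for all $i$. Thus
\[
c(K)\ge\int u_K\,d\mu\ge\lim_jc(K_j)\ge c(K).
\]
So Choquet's theorem applies, and $c(K)$ is attained by an invariant measure.
For Borel $f:Y\to[0,1]$, apply it to $A=\{(y,t):t<f(y)\}$ to get $p(f)=\sup_\mu\int f\,d\mu$.

Now let $X$ be an invariant Borel subset of $Y$ with an invariant mean $m$, and extend functions on $X$ by zero.
For Borel $f:X\to[0,1]$ we have shown that $m(f)\le\sup_\mu\int_Xf\,d\mu$, where $\mu$ ranges over the invariant measures on $Y$.
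Taking $f=1$ shows that some $\mu$ has $\mu(X)>0$.
Conditioning on $X$ can only increase the integral, so the supremum may be taken over the invariant measures on $X$.
The general case follows by rescaling $f$ and adding a constant.
\end{proof}

This proves (vi).
It also proves (ii): the invariant measures form a convex set, and by the Hahn--Banach theorem every invariant mean lies in its weak$^*$ closure in $B(X)^*$.

\subsection{From measures to flows and equidecompositions}

\begin{proof}[Proof of \textup{(iii)} and \textup{(v)}]
Let $f$ be as in (iii). By Proposition~\ref{pr:sup}, all invariant means vanish on $f$.
By Lemma~\ref{lem:cert}(b), $f=\dv\varphi^0+f_1$ with $\|\varphi^0\|\le16\kappa^2\|f\|$ and $\|f_1\|\le\|f\|/2$.
All invariant means vanish on $f_1$, so we may repeat the step.
Summing the resulting series gives $f=\dv\varphi$ with $\|\varphi\|\le32\kappa^2\|f\|$.

If $X$ has no invariant measure, then (vi) and Lemma~\ref{lem:tarski} give an $\N$-valued flow with $\dv\varphi\ge1$.
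Let $k\ge\|\sum_s\varphi_s\|$.
Since $\varphi_s\sim\varphi_s\circ s$, we have $(k+1)X\sim k+1-\dv\varphi\preceq kX$.
\end{proof}

For (iv), we first match almost everywhere and then treat the remaining set with (v).
The first step is the argument of Lyons and Nazarov \cite{LN}, as used for equidecompositions by Grabowski, M\'ath\'e and Pikhurko \cite{GMP}.
We include it because it must work for all invariant measures simultaneously.

\begin{proof}[Proof of \textup{(iv)}]
Choose a finite symmetric $Q\ni1$ with $QA=QB=X$.
Put $q=|Q|$, and choose $R$ with $\lambda^{2R}\le1/(12q^2)$.
Consider the bipartite Borel graph on disjoint copies of $A$ and $B$ in which $a$ is adjacent to $b$ if $b\in QS^RQa$.
Write $\mathcal N(V)$ for the neighborhood of a set $V$.

By Elek and Lippner \cite{EL}, a Borel matching in a bounded degree Borel graph can be turned, by flipping augmenting paths of length at most $\ell$ in a Borel way, into a Borel matching with no such paths.
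We thus obtain Borel matchings $M_0,M_1,\dots$, where $M_j$ has no augmenting path of length at most $4j+3$ and arises from $M_{j-1}$ by flipping such paths.

Let $\mu$ be an ergodic invariant measure, and put $\alpha=\mu(A)=\mu(B)\ge1/q$.

\begin{claim}\label{cl:expand}
If $V$ is a Borel subset of one side, then $\mu(\mathcal N(V))\ge\min(2\mu(V),2\alpha/3)$.
\end{claim}

\begin{proof}
Say $V\subseteq A$ and $\mu(V)>0$, and put $W=S^RV$.
The function $P^R\one_V$ is supported on $W$, so the Cauchy--Schwarz inequality and \eqref{eq:T} give
\[
\mu(W)\ge\frac{\mu(V)^2}{\|P^R\one_V\|_2^2}\ge\frac{\mu(V)}{\mu(V)+\lambda^{2R}}.
\]
We have $\mathcal N(V)\supseteq B\cap QW$ and $W\subseteq Q(B\cap QW)$.
If $\mu(V)\le1/(4q)$, then $\mu(\mathcal N(V))\ge\mu(W)/q\ge2\mu(V)$.
Otherwise $1-\mu(W)\le1/(3q)\le\alpha/3$, and $\mu(\mathcal N(V))\ge\mu(B\cap W)\ge2\alpha/3$.
\end{proof}

Let $V_0\subseteq A$ and $V'_0\subseteq B$ be the sets not matched by $M_j$. They have the same measure $u_j$.
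Define $V_{i+1}=M_j(\mathcal N(V_i))$ and $V'_{i+1}=M_j(\mathcal N(V'_i))$ for $i\le j$.
The sets $\mathcal N(V_i)$ and $\mathcal N(V'_i)$ consist of matched vertices, as there is no short augmenting path.
If $u_j>2^{-j}$, then by Claim~\ref{cl:expand} both $\mathcal N(V_j)$ and $V'_{j+1}$ have measure at least $2\alpha/3$.
These subsets of $B$ then intersect, which produces an augmenting path of length at most $4j+3$.
Hence $u_j\le2^{-j}$.

Each path flipped between $M_j$ and $M_{j+1}$ has at most $4j+8$ vertices and uses up a vertex of $V_0$.
So, on either side, the vertices whose partner changes have measure at most $(4j+8)2^{-j}$.
Let $Z$ be the saturation of the set of vertices that are not eventually matched to a fixed partner.
This Borel set does not depend on $\mu$, and $\mu(Z)=0$ by the Borel--Cantelli lemma.
The limit matching shows that $A\setminus Z\sim B\setminus Z$.

By the ergodic decomposition, $Z$ has no invariant measure.
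By (v), there is $k$ with $(k+1)Z\preceq kZ$, and hence $jZ\preceq kZ$ for all $j$.
As $Z\preceq q(B\cap Z)$, we get
\[
kq(A\cap Z)\preceq kqZ\preceq kZ\preceq kq(B\cap Z).
\]
By symmetry the two ends are equidecomposable, and therefore $kqA\sim kqB$.
\end{proof}

\subsection{Groups without property (T)}
Suppose that $\Gamma$ does not have property (T). We use a Gaussian construction, in the spirit of \cite{CW}.
By the Delorme--Guichardet theorem \cite[Section~2.12]{BHV}, $\Gamma$ acts by affine isometries on a real Hilbert space with an unbounded orbit $b(\gamma)=\gamma\cdot0$.
Let $G=(G_\gamma)_{\gamma\in\Gamma}$ be a centered Gaussian process with covariance $\langle b(\gamma),b(\delta)\rangle$.
For every $\gamma$, the process $(G_{\gamma\delta}-G_\gamma)_{\delta\in\Gamma}$ has the law of $G$.
Let $V$ be uniform in $[0,1]^\Gamma$ and independent of $G$.

Choose $\gamma_j$ with $\|b(\gamma_j)\|\ge j^3$, and let
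\[
X=\{(x,v)\in\R^\Gamma\times[0,1]^\Gamma: v\text{ is injective and }\lim_j|x(\delta\gamma_j)|=\infty\text{ for all }\delta\in\Gamma\}.
\]
This is a free Borel $\Gamma$-space under the left shift.
It has no invariant measure, since under such a measure all the variables $x(\gamma_j)$ would have the same law.

We have $\Pr(|G_{\delta\gamma_j}-G_\delta|\le j)\le j^{-2}$.
So, almost surely, $(G+t,V)\in X$ for every constant $t\in\R$.
Define a mean on $X$ by taking a limit along a nonprincipal ultrafilter:
\[
m(f)=\lim_n\ \mathbb E\ \frac1{2n}\int_{-n}^nf(G+t,V)\,dt.
\]
The shift by $\gamma^{-1}$ sends $(G+t,V)$ to $(G'+t+G_\gamma,V')$, where $(G',V')$ has the law of $(G,V)$.
Translating $t$ by $G_\gamma$ changes the inner average by at most $\|f\|\min(2,|G_\gamma|/n)$.
Hence $m$ is invariant.

This refutes (ii), (v) and (vi), and it refutes (iii) for $f=1$.
For (iv), fix $\gamma\ne1$ and let $I=\{(x,v)\in X:v(1)<1/2\le v(\gamma)\}$.
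Then $I\cap\gamma^{-1}I=\emptyset$, so $A=X\setminus I$ is syndetic.
Since $m(A)=3/4$, we cannot have $kA\sim kX$.
The proof of Theorem~\ref{thm:main} is complete. \qed

\section{Paradoxical decompositions for $\SL_n(\Z)$}\label{sec:SL}

Theorem~\ref{thm:SL} will follow from a Borel version of Tarski's theorem, which does not need property (T).
Its hypothesis is the chain of commuting generators that is familiar from the theory of cost \cite{Gab,AGN}.

\begin{prop}\label{pr:tarski}
Suppose that $\Gamma$ is generated by $s_0,\dots,s_q$, with $q\ge1$ and repetitions allowed, and that $\langle s_{i-1},s_i\rangle\cong\Z^2$ for $1\le i\le q$.
Then every free Borel $\Gamma$-space $X$ with no invariant mean is Borel paradoxical.
\end{prop}

\begin{proof}
Let $\ell\ge2$, to be chosen at the end.
Every free Borel action of $\Z^2$ has a Borel partition into rectangles with side lengths in $\{\ell,\ell+1\}$.
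This is \cite[Theorem~3.1]{GJ} for the free part of $2^{\Z^2}$, to which every free action maps equivariantly \cite{ST}.
For $1\le i\le q$, let $\mathcal R_i$ be such a partition of $X$ for the basis $s_{i-1},s_i$.
For either of these generators $s$, a rectangle $C\in\mathcal R_i$ is a union of at most $|C|/\ell$ \emph{$s$-rows} $\{x,sx,\dots,s^{a-1}x\}$ with $a\in\{\ell,\ell+1\}$.

Let $\mathcal R$ be a Borel partition into sets of uniformly bounded diameter, and let $0\le h\in B(X)$.
Define $[h]_{\mathcal R}:X\to\N$ by placing the value $\lceil\sum_Ch\rceil$ at the least point of each $C\in\mathcal R$, in a fixed Borel order, and zero elsewhere.
We abbreviate $[h]_{\mathcal R_i}$ to $[h]_i$.
If $\N$-valued functions satisfy $\sum_Cu\le\sum_Cv$ for all $C\in\mathcal R$, then $u\preceq v$.

\begin{claim}\label{cl:step}
Let $s\in\{s_0,\dots,s_q\}$, and let $h,h',\psi\in B(X)$ satisfy $h,h'\ge0$, $\|\psi\|\le1$ and $h-h'=\psi-\psi\circ s$.
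Then $[h]_1\preceq[h'+4q/\ell]_1$.
\end{claim}

\begin{proof}
First let $|i-j|=1$, and let $t$ be the generator shared by $\mathcal R_i$ and $\mathcal R_j$.
Let $\mathcal R$ consist of the nonempty intersections of a $t$-row of $\mathcal R_i$ with a $t$-row of $\mathcal R_j$.
Each row of $\mathcal R_j$ meets at most two rows of $\mathcal R_i$, so each $C\in\mathcal R_j$ contains at most $2|C|/\ell$ members of $\mathcal R$.
Comparing sums over $\mathcal R_i$ and then over $\mathcal R_j$, we get, for every $0\le g\in B(X)$,
\begin{equation}\label{eq:switch}
[g]_i\preceq[g]_{\mathcal R}\preceq[g+2/\ell]_j.
\end{equation}

Now choose $i$ with $s\in\{s_{i-1},s_i\}$.
The sum of $h-h'$ over an $s$-row telescopes and is at most $2$.
So $[h+c]_i\le[h'+c+2/\ell]_i$ for every constant $c\ge0$.
Pass from $\mathcal R_1$ to $\mathcal R_i$ by \eqref{eq:switch}, apply this inequality, and return to $\mathcal R_1$.
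This takes fewer than $2q$ steps, each adding $2/\ell$.
\end{proof}

By Lemma~\ref{lem:tarski}, there are $\varphi_i\in B(X)$ with $\sum_{i=0}^q(\varphi_i-\varphi_i\circ s_i)\ge1$.
(A term for $s_i^{-1}$ can be rewritten as a term for $s_i$.)
Choose $J\in\N$ so large that the functions $\psi_i=3\varphi_i/(4J)$ have norm at most $1/(8(q+1))$.
Note that $J$ does not depend on $\ell$.

Start from a constant $c\ge1/4$ and subtract the functions $\psi_i-\psi_i\circ s_i$ one at a time.
All the functions obtained are nonnegative, and the last is at most $c-3/(4J)$.
By Claim~\ref{cl:step},
\[
[c]_1\preceq\Bigl[c-\frac3{4J}+\frac{4q(q+1)}\ell\Bigr]_1.
\]
We apply this $J$ times, starting from $c=1$. For $\ell$ large enough, we obtain
\[
X\preceq[1]_1\preceq\Bigl[\frac14+\frac{4q(q+1)J}{\ell}\Bigr]_1\le[1/3]_1.
\]
Finally, take a Borel partition $X=A\sqcup B$ such that each part contains at least $\lceil|C|/3\rceil$ points of each $C\in\mathcal R_1$.
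Then $X\preceq A$ and $X\preceq B$, so $A\sim X\sim B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SL}]
The two alternatives clearly exclude each other.
The group $\SL_n(\Z)$ has property (T) and is generated by the elementary matrices $I+E_{ij}$, $i\ne j$.
Two of these whose off-diagonal entries share a row or a column generate $\Z^2$.
For $n\ge3$ the resulting graph on the elementary matrices is connected, so a walk through it gives a list as in Proposition~\ref{pr:tarski}.
If $X$ has no invariant measure, then it has no invariant mean by Theorem~\ref{thm:main}, and it is therefore Borel paradoxical.
\end{proof}

\section{Complexity of Borel paradoxical decompositions}\label{sec:complexity}

\begin{proof}[Proof of Theorem~\ref{thm:complexity}\textup{(i)}]
By Theorems~\ref{thm:main} and~\ref{thm:SL}, both conditions say that the coded set is null for every invariant measure on $(2^\N)^\Gamma$.
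For an analytic family of sets $A_c$, the relation $\mu(A_c)>0$ is analytic in $(\mu,c)$ \cite[Theorem~29.26]{Kec}.
So both conditions are $\mbf\Pi^1_1$.
\end{proof}

For (ii), we follow the method of \cite{TV}, which also underlies \cite{GH}.
We show that the non-dominating parts of a certain action are uniformly paradoxical, and then diagonalize against Borel codes.
We give the diagonalization in full, because we need a single reduction that separates paradoxical actions from actions with an invariant mean.

\subsection{Non-dominating orbits}
By \cite[Proposition~1.2 and the proof of Theorem~1.7]{CJMST}, the group $(\Z/2\Z)^{*3}$ has a free hyperfinite Borel action with an invariant mean.
Restricting to a subgroup, we obtain a free Borel $\F_2$-space $X_0$ that has an invariant mean and whose orbit relation is an increasing union of finite Borel equivalence relations $E_n$.
We use the standard generators, so that each orbit is a $4$-regular tree.

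For $x\in X_0$, let $N_x(r)$ be the least $n$ such that the ball of radius $r$ about $x$ lies in one $E_n$-class.
For $\tau\subseteq\N^{<\N}$, let $[\tau]$ be the set of $b\in\N^\N$ all of whose initial segments lie in $\tau$, and put
\[
X[\tau]=\{x\in X_0:\ \forall b\in[\tau]\ \forall k\ \exists r\ \ b(r)>N_x(r+k)+k\}.
\]
This set is invariant, since $N_{\gamma x}(r)\le N_x(r+|\gamma|)$.
The relation $x\in X[\tau]$ is Borel by K\"onig's lemma.
If $[\tau]=\emptyset$, then $X[\tau]=X_0$.

\begin{lem}\label{lem:nondom}
There is a Borel map $(b,x)\mapsto f_b(x)$ from $\N^\N\times X_0$ to $X_0$, with $\rho(x,f_b(x))\le1$, such that whenever $b\in[\tau]$, every point of $X[\tau]$ has at least two $f_b$-preimages.
\end{lem}

\begin{proof}
Apply Lemma~\ref{lem:unity} with $\eta=1/100$, a fixed large $k$, and $B_r=\{x:N_x(r+1)\le b(r)\}$.
The functions $w_r$ depend in a Borel way on $b$.
Let $\pi_r(x)$ be the least point of the $E_{b(r)}$-class of $x$, and put
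\[
\nu_x=\sum_{r\ge k}w_r(x)\,\delta_{\pi_r(x)}.
\]
If $x,y$ are adjacent and $w_r(x)>0$, then both lie within distance $r+1$ of one point of $B_r$, so $\pi_r(x)=\pi_r(y)$.
Therefore $\|\nu_x-\nu_y\|_1\le4\eta$.

Deleting the edge $xy$ splits the orbit into two half-trees.
Let $f_b(x)=y$ if the half containing $y$ has $\nu_x$-mass greater than $1/2$.
There is at most one such neighbor $y$, and we put $f_b(x)=x$ if there is none.

Suppose that $b\in[\tau]$.
By definition, each point of $X[\tau]$ lies in infinitely many $B_r$, so $\nu_x$ has total mass one for $x\in X[\tau]$.
Let $y\in X[\tau]$.
For at least two neighbors $x$ of $y$, the half-tree on the side of $x$ has $\nu_y$-mass at most $1/3$.
Its $\nu_x$-mass is then less than $1/2$, so $f_b(x)=y$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:complexity}(ii)}
Both sets are $\mbf\Sigma^1_2$, the first by Lemma~\ref{lem:tarski}.
Let $A\subseteq\N^\N$ be $\mbf\Sigma^1_2$.
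There is a continuous map $T$ into the nonempty trees on $\N$ such that $z\in A$ if and only if $T(z,t)$ is well-founded for some $t\in\N^\N$.
Let $\F_2$ act on $W=\N^\N\times X_0$ through the second coordinate.
We construct a Borel family of invariant sets $W_z\subseteq W$ such that $W_z$ is Borel paradoxical if $z\in A$, and has an invariant mean if $z\notin A$.
This suffices, since codes for the sections of a Borel set can be chosen in a Borel way.

Consider the following $\mbf\Pi^1_1$ property of a pair $(c,\tau)$:
\begin{itemize}
\item[$(*)$] $c$ is a Borel code for a bounded $\N$-valued flow $\varphi$ on $W$ such that $\dv\varphi\ge1$ on $\{c\}\times X[\tau]$.
\end{itemize}
Choose a continuous map $U$ into the nonempty trees such that $U(c,\tau)$ is well-founded exactly when $(*)$ holds.
Call a map between trees \emph{monotone} if it preserves proper extension.
Let $C$ be the closed set of quadruples $(z,c,\tau,b)$ such that $b\in\N^\N$ codes a pair $(t,h)$, where $t\in\N^\N$ and $h:\N^{<\N}\to\N^{<\N}$ restricts to a monotone map $T(z,t)\to U(c,\tau)$.

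\begin{claim}
There is a Borel map $(z,c)\mapsto\tau_{z,c}$ with $[\tau_{z,c}]=\{b:(z,c,\tau_{z,c},b)\in C\}$. Moreover, $[\tau_{z,c}]$ is never empty.
\end{claim}

\begin{proof}
Enumerate $\N^{<\N}$ as $u_0,u_1,\dots$ with $|u_i|\le i$, and identify its subsets with elements of $2^\N$.
Define $\tau=\tau_{z,c}$ recursively.
Let $n=|u_i|$, and put $u_i\in\tau$ if $C$ has a point whose four coordinates extend $z|n$, $c|n$, $\tau|n$ and $u_i$, respectively.
The first assertion holds because $C$ is closed.

Every tree maps monotonically into an ill-founded tree.
So if $[\tau]=\emptyset$, then $U(c,\tau)$ is well-founded, and $(*)$ holds with $X[\tau]=X_0$.
This is impossible, because $X_0$ has an invariant mean.
\end{proof}

Put $W_z=\{(c,x):x\in X[\tau_{z,c}]\}$ and $U_c=U(c,\tau_{z,c})$.
By the claim, for every $c$ some tree $T(z,t)$ maps monotonically into $U_c$.

Suppose that $z\notin A$.
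Then every $U_c$ is ill-founded, so $(*)$ fails for every pair $(c,\tau_{z,c})$.
If $W_z$ had no invariant mean, Lemma~\ref{lem:tarski} would give a flow on $W_z$, which we extend by zero, and any code $c$ for it would satisfy $(*)$ with $\tau_{z,c}$.
Hence $W_z$ has an invariant mean.

Suppose that $z\in A$.
Fix $t$ such that $T=T(z,t)$ is well-founded of least possible rank.
Then $\rk(U_c)\ge\rk(T)$ for every $c$, where nodes in the ill-founded part have rank $\infty$.
For each countable ordinal $\xi$ and each $u$, the condition $\rk_{U_c}(u)\ge\xi$ is Borel in $c$.
Define $h_c:T\to U_c$ by sending the root to the root, and sending $v^\frown i$ to the first child of $h_c(v)$ whose rank is at least $\rk_T(v^\frown i)$.
Coding $(t,h_c)$ gives a Borel map $c\mapsto b(c)\in[\tau_{z,c}]$.
By Lemma~\ref{lem:nondom}, the Borel map $(c,x)\mapsto(c,f_{b(c)}(x))$ moves points of $W_z$ by distance at most one, and each point of $W_z$ has at least two preimages.
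Choosing two of them shows that $2W_z\preceq W_z$. \qed

\section{Open problems}\label{sec:open}

\subsection{Cancellation}
Proposition~\ref{pr:tarski} uses commuting generators, which are not available in, for example, hyperbolic Kazhdan groups.

\begin{quest}
Does Theorem~\ref{thm:SL} hold for every Borel action of every group with property \textup{(T)}? Can one take $k=1$ in Theorem~\ref{thm:main}\textup{(iv)}?
\end{quest}

\subsection{A complexity dichotomy for groups}
The absence of an invariant mean is $\mbf\Pi^1_1$ for Kazhdan groups, trivial for amenable groups, and $\mbf\Sigma^1_2$-complete for $\F_2$.

\begin{quest}
Is this property either $\mbf\Pi^1_1$ or $\mbf\Sigma^1_2$-complete for every finitely generated group? Which groups fall on each side?
\end{quest}

\subsection{Hyperfiniteness}
The argument of Section~\ref{sec:complexity} needs an action that fails a property although its non-dominating parts have it uniformly.
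We do not know such an example for hyperfiniteness.

\begin{quest}
Are there a non-hyperfinite countable Borel equivalence relation $E$ on $X$ and a Borel map $x\mapsto N_x\in\N^\N$ such that $E$ is hyperfinite on $\{x:N_x(r)\le b(r)\text{ for infinitely many }r\}$, with witnesses that depend on $b\in\N^\N$ in a Borel way?
\end{quest}

\end{document}
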